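\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\e}{\varepsilon}
\newcommand{\Q}{\mathbf Q}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\stm}[2]{\par\medskip\noindent{\bf #1.} {\sl #2}\par\medskip}
\newcommand{\pf}{\noindent{\bf Proof: }}

\begin{document}

\title{\large\bf CUSP FORMS OF WEIGHT ONE AND PRIME LEVEL:\\
BOUNDS BELOW $q^{6/7}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsection*{1. Introduction}

No usable formula is known for the number of independent holomorphic cusp
forms of weight one and given level, and the known upper bounds are far from
the expected truth. Let $q\equiv3\pmod 4$ be prime, let
$\chi=\left(\frac{\cdot}{q}\right)$, and write $S_1(q)$ for the space of such
forms on $\Gamma_0(q)$ with character $\chi$. Its newforms correspond to
two-dimensional Galois representations \cite{DS}. Sorting them by projective
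image gives \cite{S}
\begin{equation}\label{dim}
\dim S_1(q)=\tfrac12(h-1)+\#N_{\rm oct}+\#N_{\rm ico},
\end{equation}
where $h\ll q^{1/2}\log q$ is the class number of $\Q(\sqrt{-q})$ and
$N_{\rm oct}$, $N_{\rm ico}$ are the sets of octahedral and icosahedral
newforms. The last two terms are conjectured to be $O(q^\e)$.

Duke \cite{Du} proved that $\dim S_1(q)\ll q^{11/12}\log^4q$, and his method
was developed by Wong \cite{W}. Michel and Venkatesh \cite{MV} then showed that
\begin{equation}\label{mv}
\dim S_1(q)\ll_\e q^{6/7+\e}.
\end{equation}
Class field theory does much better for octahedral forms. Kl\"uners \cite{Kl}
obtained
\begin{equation}\label{oct}
\#N_{\rm oct}\ll q^{1/2}\log^2q,
\end{equation}
and Bhargava and Ghate \cite{BG} treated the average over $q$. For icosahedral
forms of an individual prime level, (\ref{mv}) has to our knowledge not been
improved, even under the generalized Riemann hypothesis. We give two
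improvements, each valid for every $q$. The first is unconditional.

\stm{Theorem 1}{For every prime $q\equiv3\pmod4$,
$$\dim S_1(q)\ll q^{6/7}(\log q)^{-1/47},$$
and the implied constant is absolute.}

The second lowers the exponent, subject to a zero-free region. Normalize the
$L$-function $L(s,E)$ of an elliptic curve so that its critical line is
$\Re s=1/2$. Let $R(\kappa)$ be the hypothesis that $L(s,E)\ne0$ for
$\Re s>1/2+\kappa$ whenever $E$ is defined over $\Q$ and all its points of
order two are rational.

\stm{Theorem 2}{Let $0\le\kappa<1/15$ and assume $R(\kappa)$. Then for every
prime $q\equiv3\pmod 4$,
$$\dim S_1(q)\ll_{\kappa,\e}q^{\alpha+\e},\qquad
\alpha=\frac{41+33\kappa}{48+36\kappa}<\frac67.$$
In particular, the Riemann hypothesis for elliptic curves over $\Q$ implies
that $\dim S_1(q)\ll_\e q^{41/48+\e}$.}

We have not been able to save a power of $q$ over (\ref{mv}) unconditionally,
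and the conjecture above remains open. Proofs of the Riemann hypothesis for
Dedekind and Artin $L$-functions have recently been announced (see \cite{Liu}
and the references there). They are not used here, and we do not know that
they extend to $L(s,E)$.

Both proofs begin as in \cite{Du} and \cite{MV}. The coefficients of an
icosahedral form at twelfth powers have nonzero mean, so many such forms would
make a certain sum of Kloosterman sums large. Weil's bound, applied term by
term, then gives (\ref{mv}). For Theorem~1 we use the fact that a Kloosterman
sum to a composite modulus is usually smaller than the square root of the
modulus, adapting an argument of Fouvry and Michel \cite{FM}. For Theorem~2 we
obtain cancellation between the terms. We apply Cauchy's inequality with the
modulus outside the square, and replace a short variable running over sixth
powers by one running over all integers. After Poisson summation the
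off-diagonal terms are multiplicative in the modulus, and are essentially the
coefficients of $1/L(s,E)$. The idea of summing over moduli by means of
Hasse--Weil $L$-functions comes from the work of Hooley \cite{Ho} and
Heath-Brown \cite{HB} on cubic forms.

As in \cite{Du}, the bounds carry over to modular curves and number fields.
Let $X_0^*(q)$ be the quotient of $X_0(q)$ by the Fricke involution.

\stm{Corollary}{The bound of Theorem 1, and under $R(\kappa)$ that of
Theorem~2, also holds for

(a) the number of non-real quintic fields of discriminant $q^2$ with Galois
group $A_5$, for prime $q\equiv3\pmod4$;

(b) the dimension of the space of holomorphic differentials on $X_0^*(q)$
vanishing to order at least $m$ at the cusp, for prime $q=24m-1$.}

From now on $q$ is large. The letter $p$ denotes a prime, $d(k)$ is the
divisor function, $e(x)=e^{2\pi ix}$, and $\e>0$ may change from line to line.
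We fix a smooth function $0\le V\le1$ which is supported in $[1/2,3]$ and
equals $1$ on $[1,2]$.

\subsection*{2. Fourier coefficients at squares}

Let $N_1(q)$ be the set of normalized newforms $f=\sum a_f(n)e(nz)$ in
$S_1(q)$. They are orthogonal for
$\langle f,g\rangle=\int_{\Gamma_0(q)\backslash\mathbf H}f\bar g\,y^{-1}dx\,dy$.
Let $S(a,b;k)$ be the Kloosterman sum, for which Weil's bound
\cite[Corollary 11.12]{IK} reads
\begin{equation}\label{weil}
|S(a,b;k)|\le d(k)\,(a,b,k)^{1/2}k^{1/2}.
\end{equation}
A bar over an integer denotes its inverse to the relevant modulus. We need
the following consequence of the method behind Kuznetsov's formula.

\stm{Proposition 1}{There is a fixed smooth function $\phi$ on $(0,\infty)$,
vanishing on $(0,1]$ and with $\phi$ and $\phi'$ bounded, such that for all
real numbers $b_m$, $1\le m<q$,
$$\sum_{f\in N_1(q)}\frac1{\langle f,f\rangle}
\Big|\sum_mb_ma_f(m^2)\Big|^2\ll\sum_mb_m^2+|\mathcal E|,$$
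where the implied constant is absolute and
$$\mathcal E=\sum_{m_1,m_2}\frac{b_{m_1}b_{m_2}}{\sqrt{m_1m_2}}
\sum_{k<q}\chi(k)\cos\Big(\frac{4\pi m_1m_2\bar k}{q}\Big)
\frac{S(\bar qm_1^2,\bar qm_2^2;k)}{\sqrt k}\,
\phi\Big(\frac{m_1m_2}{qk}\Big).$$}

\pf Fix a real smooth $\psi$ supported in $[1,2]$ with
$\int\psi(y)e^{-2\pi y}dy/y=1$. Put
$$U_n(z)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(q)}
\chi(d)(cz+d)^{-1}\psi(n\Im\gamma z)\,e(n\Re\gamma z),$$
where $(c,d)$ is the lower row of $\gamma$ and $\Gamma_\infty\ni-1$ is the
stabilizer of $\infty$. This function transforms like an element of $S_1(q)$
and has compact support modulo $\Gamma_0(q)$. Unfolding gives
$\langle f,U_n\rangle=a_f(n)$.

To compute $\langle U_m,U_n\rangle$, unfold $U_n$ and group the terms of $U_m$
with $c>0$ according to $d$ modulo $c$. Use $\gamma z=a/c-1/(c(cz+d))$ and
substitute $z+d/c=\xi w/n$, where $\xi=\sqrt{mn}/c$. This gives
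\begin{equation}\label{inner}
\langle U_m,U_n\rangle=\delta_{mn}\int\psi(y)^2\frac{dy}y+
\sum_{c>0,\ q\mid c}\frac{S_\chi(m,n;c)}{c}\,I\Big(\frac{\sqrt{mn}}c\Big),
\end{equation}
where $S_\chi(m,n;c)=\sum_{ad\equiv1\,(c)}\chi(d)e((ma+nd)/c)$ and
$$I(\xi)=\int_0^\infty\!\!\int_{-\infty}^\infty
\psi(y)\,\psi\Big(\frac y{|w|^2}\Big)\,
e\Big(-\xi v-\frac{\xi v}{|w|^2}\Big)\frac{dv\,dy}{w\,y},
\qquad w=v+\frac{iy}\xi.$$
On the support of the integrand, $1/2\le|w|^2\le2$ and
$y^2/\xi^2\le|w|^2\le y$. So $I$ is smooth and vanishes for $\xi\le1$. For
$\xi\ge4$ we also have $1/2\le|v|\le2$. Since
$\xi v/|w|^2=\xi/v-y^2/(\xi v|w|^2)$, we may then write
$$I(\xi)=\int B(v,\xi^{-1})\,e\big(-\xi(v+v^{-1})\big)\,dv,$$
with $B$ smooth on $\mathbf R\times[0,1/4]$ and supported in $1/2\le|v|\le2$.
The second derivative test gives $I(\xi),I'(\xi)\ll\xi^{-1/2}$. Hence
$\phi(\xi)=\xi^{1/2}I(\xi)$ has the stated properties.

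Now take $m=m_1^2$ and $n=m_2^2$ in (\ref{inner}). Only $c=qk$ with
$k<m_1m_2/q<q$ contribute. For these, the Chinese remainder theorem and
Sali\'e's evaluation \cite[Lemma 12.4]{IK} give
$$S_\chi(m_1^2,m_2^2;qk)=2i\sqrt q\,\chi(k)
\cos\Big(\frac{4\pi m_1m_2\bar k}q\Big)S(\bar qm_1^2,\bar qm_2^2;k).$$
The Proposition is now Bessel's inequality for $\sum b_mU_{m^2}$. $\Box$

\subsection*{3. Icosahedral newforms at twelfth powers}

The pointwise identity for $a_f(p^{12})$ and the bound for
$\langle f,f\rangle$ used in \cite{Du} would cost more powers of $\log q$ than
Theorem~1 can afford. We avoid this loss by discarding a small set of forms.

\stm{Proposition 2}{There is an absolute constant $c$ such that the following
hold for all but $O(q^{1/2})$ of the forms $f\in N_{\rm ico}$, and for all $X$
with $q^{1/100}\le X\le q^{1/2}$:
\begin{align*}
{\rm(a)}\quad&\langle f,f\rangle\ll q(\log\log q)^c,\\
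{\rm(b)}\quad&\sum_l\mu^2(l)\,a_f(l^{12})V(l/X)\gg X(\log\log q)^{-c},\\
{\rm(c)}\quad&\sum_pa_f(p^{12})V(p/X)\gg X/\log X.
\end{align*}}

We use a standard lemma, which goes back to Littlewood.

\stm{Lemma 1}{Fix $1/2\le\theta<1$ and $\e>0$. Let $L(s)$ be given for
$\Re s>1$ by an Euler product of degree at most $5$ with local roots of
modulus at most $1$. Let $t$ be real and $C$ sufficiently large. Suppose that
$L(s)$ is holomorphic and $0<|L(s)|\le C$ for $\Re s>\theta$,
$|\Im s-t|\le2\log C$. Then
$$|\log L(\sigma+it)|\le\e\log C\quad(\sigma\ge\theta+\e),\qquad
\log L(1+it)\ll\log\log\log C.$$}

\pf We may assume that $\theta+\e<1$ and $\sigma\le5/4$. Put
$\theta_1=\theta+\e/2$. By the Borel--Carath\'eodory theorem,
$\log L(s)\ll\log C$ for $\Re s\ge\theta_1$, $|\Im s-t|\le\log C$. Write
$\log L(s)=\sum b(n)n^{-s}$, and take $s=\sigma+it$ and
$Z=(\log C)^{1/(1-\theta_1)}$. In
$$\sum_n\frac{b(n)}{n^s}e^{-n/Z}
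=\frac1{2\pi i}\int_{\Re w=1}\log L(s+w)\,\Gamma(w)Z^w\,dw$$
move the part $|\Im w|\le\log C$ of the contour to $\Re w=\theta_1-\sigma$. The
right side becomes $\log L(s)+O(1+Z^{1-\sigma})$. Since $b(n)$ is bounded and
supported on prime powers, $\log L(s)\ll(1+Z^{1-\sigma})\log\log Z$. Both
assertions follow. $\Box$

\medskip\noindent{\bf Proof of Proposition 2:}
Let $\rho$ be the representation attached to $f\in N_{\rm ico}$ by \cite{DS}.
It has conductor $q$ and determinant $\chi$, so its restriction to inertia at
$q$ is $1\oplus\chi$. The $A_5$-extension $\Omega_f/\Q$ cut out by its
projectivization therefore has discriminant $q^{30}$. A given field arises
from at most four forms. Indeed, $A_5$ has two embeddings in
$PGL_2(\mathbf C)$ up to conjugacy, and two lifts of determinant $\chi$ which
are unramified outside $q$ differ by a twist by $1$ or $\chi$.

Let $\tau_3={\rm Ad}\,\rho$, $\tau_3'$, $\tau_4$, $\tau_5$ be the nontrivial
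irreducible representations of ${\rm Gal}(\Omega_f/\Q)$, indexed by dimension.
Their $L$-functions are entire. To see this, let $f'$ and $\rho'$ be the
conjugates of $f$ and $\rho$ under an automorphism of $\mathbf C$ which fixes
$i$ and moves $\sqrt5$. The scalars in the image of $\rho$ are fourth roots of
unity, so $\tau_3'={\rm Ad}\,\rho'$ and $\tau_4=\rho\otimes(\rho')^\vee$. Thus
$\tau_3$ and $\tau_3'$ are covered by \cite{GJ}, and $\tau_4$ by
Rankin--Selberg theory \cite{Li}. Finally, $\tau_5$ is induced from a cubic
character of $A_4$. It follows that a zero of any of these four $L$-functions
is a zero of $\zeta_{\Omega_f}/\zeta$.

We apply the density theorem of Thorner and Zaman \cite{TZ}. It concerns a
family of Galois extensions $\Omega/\Q$ with a fixed nontrivial group $G$ and
discriminants at most $Q$ in absolute value, any two of which meet only in
$\Q$. It states that, for $1/2\le\sigma\le1$ and $Q,T\ge2$, the total number of
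zeros of the functions $\zeta_\Omega/\zeta$ in $\Re s>\sigma$, $|\Im s|\le T$ is
$$\ll_G(QT)^{c_G(1-\sigma)}(\log QT)^{c_G},$$
where $c_G$ depends only on $G$. Since $A_5$ is simple, the theorem applies to
the fields $\Omega_f$. So there is an absolute $0<\delta<1/2$ such that, for
all but $O(q^{1/2})$ forms $f$, none of the four functions $L(s,\tau)$ vanishes
in $\Re s>1-\delta$, $|\Im s|\le q$. For such $f$, Lemma~1 and the convexity
bound give
\begin{equation}\label{logL}
\begin{gathered}
|\log L(s,\tau)|\le\e\log q\qquad(\Re s\ge1-\delta/2,\ |\Im s|\le q/2),\\
\log L(1,\tau)\ll\log\log\log q.
\end{gathered}
\end{equation}
Part (a) follows, because the Rankin--Selberg method gives
$\langle f,f\rangle\asymp qL(1,\tau_3)$.

For $p\ne q$, the coefficient $a_f(p^{12})$ is the trace of Frobenius on
${\rm Sym}^{12}\rho$. This representation factors through $A_5$, and its trace
at a rotation through $2\vartheta$ is $\sin13\vartheta/\sin\vartheta$. On the
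classes of orders $1,2,3,5,5$ the values are $13,1,1,(1\pm\sqrt5)/2$. Comparison
with the character table shows that
\begin{equation}\label{sym}
{\rm Sym}^{12}\rho=1\oplus\tau_3\oplus\tau_4\oplus\tau_5.
\end{equation}
Hence
$$\prod_{p\ne q}\big(1+a_f(p^{12})p^{-s}\big)
=\zeta(s)L(s,\tau_3)L(s,\tau_4)L(s,\tau_5)H(s),$$
where $H$ is holomorphic and uniformly bounded for $\Re s\ge3/4$. Also
$H(1)\gg1$, since $a_f(p^{12})>-1$. Apply Mellin inversion to the sum in (b),
and move the part $|\Im s|\le q/2$ of the contour to $\Re s=1-\delta/2$. By
(\ref{logL}), the residue at $s=1$ is $\gg X(\log\log q)^{-c}$. By
(\ref{logL}) and the rapid decay of the Mellin transform of $V$, the remaining
integrals are $O(X^{1-\delta/2}q^\e)$. This proves (b).

The same contour, applied to $\log L(s,\tau)$, gives
$$\sum_p{\rm tr}\,\tau({\rm Frob}_p)V(p/X)\ll X^{1-\delta/2}\log q$$
for each nontrivial $\tau$. Part (c) follows from (\ref{sym}) and the prime
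number theorem. $\Box$

\subsection*{4. The mean size of Kloosterman sums}

Put $\beta=1-8/(3\pi)=0.1511\ldots$. The next estimate is a variant of the
upper bound in \cite{FM}. The average over $l_1,l_2$ supplies the uniformity
in $q$ that we need.

\stm{Proposition 3}{If $X\ge q^{1/8}$ and $X^2\le K<q$, then
$$\sum_{l_1,l_2\le X}\ \sum_{k\le K}
\frac{|S(\bar ql_1^{12},\bar ql_2^{12};k)|}{\sqrt k}
\ll_\e X^2K(\log q)^{-\beta+\e}.$$}

Let $M$ be the multiplicative function defined by
$$M(p^j)=\max_{p\nmid a}\ p^{-5j/2}\sum_{l_1,l_2\bmod p^j}
|S(al_1^{12},al_2^{12};p^j)|.$$

\stm{Lemma 2}{We have $M(p^j)\le(j+1)(1+p^{j/2-2})$, and $M(p)\to8/(3\pi)$ as
$p\to\infty$.}

\pf The first claim follows from (\ref{weil}), since $p$ divides both $l_1$
and $l_2$ for a proportion $p^{-2}$ of the pairs.

For $p\nmid x$ write $S(1,x;p)=2\sqrt p\cos\vartheta(x)$. The Kloosterman sheaf
has geometric monodromy group $SL_2$, is tame at $0$, and has slopes $1/2$ at
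$\infty$ \cite[Theorems 4.1.1 and 11.1]{Ka}. So for $n\ge1$ its $n$th symmetric
power, twisted by any multiplicative character $\eta$, is geometrically
irreducible of rank $n+1$, with Swan conductor at most $(n+1)/2$. Deligne's
theorem \cite{De} gives
$$\Big|\sum_{x\ne0}\eta(x)\frac{\sin(n+1)\vartheta(x)}{\sin\vartheta(x)}\Big|
\le(n+1)\sqrt p.$$
Using the characters with $\eta^{12}=1$, we see that the angles
$\vartheta(by^{12})$, $y\ne0$, become equidistributed for
$\frac2\pi\sin^2\vartheta\,d\vartheta$, uniformly in $b\ne0$. The mean of
$|2\cos\vartheta|$ for this measure is $8/(3\pi)$. If $p\nmid l_1l_2$ then
$S(al_1^{12},al_2^{12};p)=S(1,a^2(l_1l_2)^{12};p)$, and the other pairs
contribute $O(1/p)$ to $M(p)$. $\Box$

\medskip\noindent{\bf Proof of Proposition 3:}
Let $z=\exp(\log q/(\log\log q)^2)$. Write $k=k_1k_2$, where the prime factors
of $k_1$ are at most $z$ and those of $k_2$ exceed $z$. Put $g=(l_1,l_2)$.
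Since
$$\sum_{k\le K}d(k)^2(g^{12},k)\ll d(g^{12})^3K\log^3q\ll gK\log^3q,$$
Cauchy's inequality and (\ref{weil}) show that a set $\mathcal K$ of moduli
contributes
$$\ll(gK\,\#\mathcal K)^{1/2}\log^2q$$
for each pair $l_1,l_2$. There are at most $X^2/g^2$ pairs with a given $g$. So
the pairs with $g>z$ contribute $O(X^2Kz^{-1/2}\log^2q)$, which is negligible.
By Rankin's trick, the number of $k\le K$ with $k_1>X$ is at most
$$KX^{-1/\log z}\prod_{p\le z}\big(1-p^{-1+1/\log z}\big)^{-1}
\ll K(\log q)^{-10}.$$
These moduli are therefore negligible too.

In the remaining terms $(g,k_2)=1$ and $k_1\le X$. Twisted multiplicativity
and (\ref{weil}) bound the summand by
$$d(k_2)\,k_1^{-1/2}\,|S(al_1^{12},al_2^{12};k_1)|,\qquad
a\equiv\overline{qk_2}\pmod{k_1}.$$
Sum this over all $l_1,l_2\le X$, in residue classes modulo $k_1$. By the
Chinese remainder theorem the result is $\ll X^2M(k_1)d(k_2)$.

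For multiplicative $0\le u(n)\le d(n)$ one has
$\sum_{n\le x}u(n)\ll(x/\log x)\sum_{n\le x}u(n)/n$; see
\cite[Theorem 01]{HT}. As $K/k_1\ge q^{1/8}$, this gives
$$\sum_{k_2\le K/k_1}d(k_2)\ll\frac K{k_1\log q}
\prod_{z<p\le q}\Big(1-\frac1p\Big)^{-2}
\ll\frac{K(\log\log q)^4}{k_1\log q}.$$
Finally, $\sum_{k_1}M(k_1)/k_1\ll_\e(\log q)^{8/(3\pi)+\e}$ by Lemma~2. $\Box$

\subsection*{5. Correlations of Kloosterman sums and elliptic curves}

With a star denoting a sum over invertible residues, put
$$F_k(a)=\frac1{\sqrt k}\sideset{}{^*}\sum_{x\bmod k}
e\Big(\frac{a(x+\bar x-2)}k\Big)
=e\Big(-\frac{2a}k\Big)\frac{S(a,a;k)}{\sqrt k}.$$
Then $|F_k(a)|\le d(k)$ for $(a,k)=1$. Theorem~2 rests on the following mean
value estimate, in which $\mathcal R$ may be very sparse and $Y$ much smaller
than the modulus.

\stm{Proposition 4}{Assume $R(\kappa)$, where $0\le\kappa<1/2$. Let
$\mathcal R$ be a set of $R$ positive integers, each at most $q^2$ and prime to
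$q$, and let $|\beta_r|\le1$. For $1\le K<q/3$ and $Y\ge1$,
$$\sum_{K\le k<2K}\ \sum_{\substack{1\le n\le Y\\(n,k)=1}}
\Big|\sum_{\substack{r\in\mathcal R\\(r,k)=1}}\beta_rF_k(nr\bar q)\Big|^2
\ll_{\kappa,\e}q^\e\big(KYR+K^{1+\kappa}R^2+K^{1/2}YR^2\big).$$}

For positive integers $r_1\ne r_2$ and an integer $\nu$, define
$$G_\nu(k)=\sideset{}{^*}\sum_{b\bmod k}F_k(br_1)\overline{F_k(br_2)}\,
e\Big(\frac{b\nu}k\Big)$$
if $(k,r_1r_2)=1$, and $G_\nu(k)=0$ otherwise. Clearly
\begin{equation}\label{triv}
|G_\nu(k)|\le k\,d(k)^2.
\end{equation}
Put
\begin{align*}
Q(u)&=u(u+4r_1)(u+\nu)(u+\nu+4r_2),\\
\Delta&=2r_1r_2\,\nu(\nu-4r_1)(\nu+4r_2)(\nu-4r_1+4r_2).
\end{align*}
If $\Delta\ne0$, then $Q$ has four distinct integer roots. In that case
$w^2=Q(u)$ defines an elliptic curve $E/\Q$ whose points of order two are all
rational, and which has good reduction at every $p\nmid\Delta$. For such $p$
write $\#E(\mathbf F_p)=p+1-a_p(E)$.

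\stm{Lemma 3}{The function $G_\nu$ is multiplicative.

(a) If $p\nmid\Delta$, then $G_\nu(p)=-a_p(E)-1-1/p$, and $G_\nu(p^j)=0$ for
$j\ge2$.

(b) If $\nu\in\{0,4r_1-4r_2\}$ and $p\nmid2r_1r_2(r_1-r_2)$, then
$|G_\nu(p)|\le3$.}

\pf Let $J(x,y)=r_1(x+x^{-1}-2)-r_2(y+y^{-1}-2)+\nu$. For $(k,r_1r_2)=1$,
opening both factors $F_k$ gives
$$G_\nu(k)=\frac1k\sideset{}{^*}\sum_{x,y\bmod k}c_k(J(x,y)),$$
where $c_k$ is the Ramanujan sum. This shows multiplicativity.

Let $p\nmid2r_1r_2$, and let $N(p^j)$ count the invertible solutions of
$J\equiv0\pmod{p^j}$. Then
$$G_\nu(p)=N(p)-\frac{(p-1)^2}p,\qquad
G_\nu(p^j)=N(p^j)-pN(p^{j-1})\quad(j\ge2).$$
The equation $r_i(x+x^{-1}-2)=u$ has $1+\big(\frac{u(u+4r_i)}p\big)$ solutions
modulo $p$. The Legendre symbol of a monic separable quadratic polynomial has
sum $-1$. Hence $N(p)=p-2+\sum_u\big(\frac{Q(u)}p\big)$, and
\begin{equation}\label{Gp}
G_\nu(p)=\sum_{u\bmod p}\Big(\frac{Q(u)}p\Big)-\frac1p.
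\end{equation}

In case (a) the sum in (\ref{Gp}) equals $-a_p(E)-1$, because $w^2=Q(u)$ has
two rational points at infinity. Both partial derivatives of $J$ vanish only
when $x=\pm1$ and $y=\pm1$, and the values of $J$ at these points divide
$\Delta$. So $J=0$ is smooth modulo $p$, and Hensel's lemma gives
$N(p^j)=pN(p^{j-1})$.

In case (b), $Q$ is modulo $p$ the square of a linear polynomial times a monic
separable quadratic. The sum in (\ref{Gp}) then has absolute value at most
$2$. $\Box$

\medskip\noindent{\bf Proof of Proposition 4:}
Choose a Schwartz function $\omega\ge0$ with $\omega\ge1$ on $[0,1]$ and with
Fourier transform $\hat\omega$ supported in $[-1,1]$. By positivity we may
insert the weight $V(k/K)\omega(n/Y)$, and sum over all $k$ and all integers
$n$ prime to $k$. Expand the square. The terms with $r_1=r_2$ contribute
$O(q^\e KYR)$.

Fix $r_1\ne r_2$. Apply Poisson summation to $n$ modulo $k$, and put
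$n\equiv qb$. Apart from the factor $\beta_{r_1}\bar\beta_{r_2}$, this pair
contributes
\begin{equation}\label{poisson}
Y\sum_{|t|\le3K/Y}\ \sum_k\frac{G_{qt}(k)}k\,W_t\Big(\frac kK\Big),\qquad
W_t(x)=V(x)\,\hat\omega\Big(\frac{tY}{Kx}\Big).
\end{equation}
Each derivative of $W_t$ is bounded uniformly in $t$, $K$ and $Y$. It suffices
to show that (\ref{poisson}) is $\ll q^\e(K^{1+\kappa}+K^{1/2}Y)$. Put $\nu=qt$.
We shall use the fact that a product of bounded factors, one for each prime
divisor of a nonzero integer of size $q^{O(1)}$, is $O(q^\e)$.

Suppose first that $\Delta=0$. Since $q\nmid2r_1r_2$, this forces $\nu=0$ or
$\nu=4r_1-4r_2$, so at most two values of $t$ occur. Lemma~3(b) and
(\ref{triv}) give
$$\sum_{k\le3K}\frac{|G_\nu(k)|}k\ll K^{1/2+\e}\prod_p
\sum_{j\ge0}\frac{|G_\nu(p^j)|}{p^{j(3/2+\e)}}\ll q^\e K^{1/2}.$$
These values of $t$ contribute $O(q^\e K^{1/2}Y)$ to (\ref{poisson}).

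Now suppose that $\Delta\ne0$, and let $Z(s)=\sum_kG_\nu(k)k^{-1-s}$. For
$p\nmid\Delta$, the Euler factors of $Z(s)$ and of $L(s+1/2,E)^{-1}$ are
respectively
$$1-\frac{a_p(E)+1+1/p}{p^{1+s}}\qquad\text{and}\qquad
1-\frac{a_p(E)}{p^{1+s}}+\frac1{p^{1+2s}}.$$
By Hasse's bound, their ratio is $1+O(p^{-1-\e})$ for $\Re s\ge\e$. For
$p\mid\Delta$, the ratio of the two Euler factors is holomorphic and $O_\e(1)$
in this half-plane, by (\ref{triv}). Since $|\Delta|\le q^{O(1)}$, the function
$Z(s)L(s+1/2,E)$ is holomorphic and $O(q^\e)$ there.

The curve $E$ is modular \cite{BCDT} and has conductor $q^{O(1)}$. So
$R(\kappa)$, the convexity bound and Lemma~1 show that $Z(s)$ is holomorphic
for $\Re s>\kappa$, with
$$Z(s)\ll\big(q(1+|\Im s|)\big)^\e\qquad(\Re s\ge\kappa+\e).$$
By Mellin inversion, the sum over $k$ in (\ref{poisson}) is $O(q^\e K^\kappa)$.
As $t\ne0$, there are at most $6K/Y$ such values of $t$, and together they
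contribute $O(q^\e K^{1+\kappa})$. $\Box$

\subsection*{6. Counting newforms and quintic fields}

It remains to choose the coefficients in Proposition~1.

\stm{Proposition 5}{(a) Unconditionally,
$\#N_{\rm ico}\ll_\e q^{6/7}(\log q)^{-\beta/7+\e}$.

(b) Under the hypotheses of Theorem 2, $\#N_{\rm ico}\ll_{\kappa,\e}q^{\alpha+\e}$.}

\pf Both bounds exceed $q^{1/2}$, so it is enough to estimate the number $N$
of forms which satisfy the conclusions of Proposition~2.

\medskip
(a) Let $X=q^{1/7}(\log q)^{\beta/7}$. Take $b_m=\mu^2(l)V(l/X)$ if $m=l^6$, and
$b_m=0$ otherwise. Only moduli $k\le(3X)^{12}/q$ occur in $\mathcal E$.
Proposition~3, with $3X$ in place of $X$, gives
$$\mathcal E\ll X^{-6}\cdot X^2\cdot\frac{X^{12}}q(\log q)^{-\beta+\e}.$$
By Propositions 1, 2(a) and 2(b),
$$\frac{NX^2}{q(\log\log q)^{3c}}\ll X+\frac{X^8}q(\log q)^{-\beta+\e}.$$
Since $X^7=q(\log q)^\beta$, we obtain $N\ll qX^{-1}(\log q)^\e$, as required.

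\medskip
(b) Put $D=48+36\kappa$ and
$$P_1=q^{(1+3\kappa)/D},\qquad P_2=q^{6/D},\qquad X=P_1P_2,\qquad
K=X^{12}/q=q^{36/D}.$$
These satisfy
\begin{equation}\label{par}
6P_1<P_2,\qquad X^6\le q^{7/8},\qquad P_1^{12}=P_2^2K^\kappa,\qquad
P_2^2\le K^{1/2}.
\end{equation}
Take $b_m=V(p_1/P_1)V(p_2/P_2)$ if $m=(p_1p_2)^6$ with primes $p_1<p_2$, and
$b_m=0$ otherwise. Then $\sum b_ma_f(m^2)$ is a product of two sums of the kind
in Proposition~2(c). So Propositions 1 and 2 give
\begin{equation}\label{amp}
NX^2\ll q^{1+\e}(X+|\mathcal E|).
\end{equation}
Only moduli $k\ll K$ occur in $\mathcal E$.

We first remove the terms with $(k,m_1m_2)>1$. There are $O(X^2/P_1)$ pairs
with $(m_1,m_2)>1$, and for each of them the sum over $k$ is $O(q^\e K)$ by
(\ref{weil}). For each coprime pair there are $O(K/P_1)$ moduli with
$(k,m_1m_2)>1$, and each gives a term of size $O(q^\e)$. The total removed
from $\mathcal E$ is therefore
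\begin{equation}\label{gcd}
\ll q^\e X^{-4}K/P_1.
\end{equation}

In the other terms put $m=m_1m_2$. Then
$S(\bar qm_1^2,\bar qm_2^2;k)=S(m\bar q,m\bar q;k)$, which is real. The
reciprocity relation $\bar k/q+\bar q/k\equiv1/(qk)\pmod1$ gives
$$\cos\Big(\frac{4\pi m\bar k}q\Big)\frac{S(m\bar q,m\bar q;k)}{\sqrt k}
=\Re\Big(e\Big(\frac{2m}{qk}\Big)F_k(m\bar q)\Big).$$
Write $m=nr$, where $n$ collects the two primes of size $P_1$ and $r$ the two
of size $P_2$. Thus $n\le Y=(3P_1)^{12}$ takes $O(P_1^2)$ values, and
$r\le q^2$ takes $O(P_2^2)$ values, all prime to $q$. Splitting $k$ dyadically,
we must bound $O(\log q)$ sums of the form
$$\mathcal E_0=X^{-6}\sum_{K_0\le k<2K_0}\chi(k)
\sum_{\substack{n,r\\(nr,k)=1}}\alpha_n\beta_rF_k(nr\bar q)\,
\phi^*\Big(\frac{nr}{qk}\Big).$$
Here $1\le K_0\ll K$,\, $\alpha_n,\beta_r\ll1$, and $\phi^*(\xi)$ is
$\phi(\xi)e(2\xi)$ or $\overline{\phi(\xi)}e(2\xi)$.

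The argument of $\phi^*$ is of order $T=K/K_0\gg1$. Cut $\phi^*$ off smoothly
to this range and regard it as a function of $\log\xi$. Its $L^2$ norm is
$O(1)$ and that of its derivative is $O(T)$. By Plancherel's theorem and
Cauchy's inequality, its Fourier transform has $L^1$ norm $O(T^{1/2})$. Hence
Fourier inversion separates $n$, $r$ and $k$ at the cost of a factor
$T^{1/2}$, and changes the coefficients only by factors of modulus one.

Now apply Cauchy's inequality to the sum over $k$ and $n$, which has
$O(K_0P_1^2)$ terms. Then enlarge the range of $n$ to all integers up to $Y$
prime to $k$, and use Proposition~4. This gives
$$\mathcal E_0\ll q^\e X^{-6}\big(TK_0P_1^2\big)^{1/2}
\big(K_0P_1^{12}P_2^2+K_0^{1+\kappa}P_2^4+K_0^{1/2}P_1^{12}P_2^4\big)^{1/2}.$$
By (\ref{par}), each term in the last bracket is $O(K^{1+\kappa}P_2^4)$. Since
$TK_0=K$, we conclude, together with (\ref{gcd}), that
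$$\mathcal E\ll q^\e X^{-4}K^{1+\kappa/2}/P_1.$$
Inserting this in (\ref{amp}) yields
$$N\ll q^\e\Big(\frac qX+\frac{X^6K^{\kappa/2}}{P_1}\Big).$$
Both terms in the bracket equal $q^{(41+33\kappa)/D}=q^\alpha$. $\Box$

\medskip
Theorems 1 and 2 follow from (\ref{dim}), (\ref{oct}) and Proposition~5, since
$\beta/7=0.02159\ldots>1/47$.

For part (a) of the Corollary, \cite[Theorem 8]{S} attaches to each such
quintic field an icosahedral representation of conductor $q$ and determinant
$\chi$, whose projectivization cuts out the normal closure of the field. By
\cite{KW} it comes from a form in $N_{\rm ico}$, so there are at most
$\#N_{\rm ico}$ such fields up to isomorphism. For part (b), the dimension in
question is $\frac12\dim S_1(q)-\frac14(h-1)$; see \cite{S} and
\cite[\S4]{Du}.

\end{document}
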